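\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,amscd}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Emp}[Thm]{}
\numberwithin{equation}{section}

\newcommand{\on}{\operatorname}
\newcommand{\Shv}{\on{Shv}}
\newcommand{\Fix}{\on{Fix}}
\newcommand{\Sht}{\on{Sht}}
\newcommand{\Tr}{\on{Tr}}
\newcommand{\Fr}{\on{Fr}}
\newcommand{\Id}{\on{Id}}
\newcommand{\CH}{\on{CH}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\Spec}{\on{Spec}}
\newcommand{\Df}{\on{Def}}
\newcommand{\Hk}{\on{Hk}}
\newcommand{\Bun}{\on{Bun}}
\newcommand{\pt}{\on{pt}}
\newcommand{\pr}{\on{pr}}
\newcommand{\ev}{\on{ev}}
\newcommand{\cHom}{\mathcal{H}om}
\newcommand{\one}{\mathbf{1}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\BA}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
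\newcommand{\fq}{\mathbb{F}_q}
\newcommand{\Ql}{\mathbb{Q}_\ell}
\newcommand{\Dt}{\Delta}
\newcommand{\wt}{\widetilde}
\newcommand{\lra}{\longrightarrow}
\newcommand{\tw}[1]{\langle #1\rangle}
\newcommand{\mm}{/\!\!/}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CZ}{\mathcal{Z}}

\begin{document}

\title{Virtual fundamental classes as Frobenius traces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that traces of Frobenius-twisted cohomological correspondences on derived Artin stacks commute with pullbacks whenever the pullback is defined. No smoothness or quasi-compactness is assumed, and the result holds both for rational motives and for $\ell$-adic sheaves.

As an application, we prove the Trace Conjecture of Feng, Yun and Zhang for all ranks and any number of legs: virtual fundamental classes of special cycles on stacks of Hermitian shtukas are traces of Hecke correspondences on derived Hitchin stacks. We also obtain a Lefschetz formula for virtual numbers of fixed points on singular varieties.
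\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\begin{Emp} \label{E:intro}
Let $k$ be a perfect field. A {\em stack} will mean a derived, possibly higher, Artin stack locally almost of finite type over $k$. All fiber products are derived.

\smallskip

(a) For a stack $X$, let $\Shv(X)$ be the category of motivic sheaves on $X$ with rational coefficients, with unit $\one_X$ and dualizing object $\om_X$. We write $\tw{n}:=(n)[2n]$ and
\[
\CH_n(X):=\Hom(\one_X\tw{n},\om_X).
\]
By Khan \cite{Kh}, a quasi-smooth morphism $a:X\to Y$ of relative dimension $\delta$ has a fundamental class $[a]:\one_X\tw{\delta}\to a^!\one_Y$, which induces a map $a^!:\CH_n(Y)\to\CH_{n+\delta}(X)$. For $Y=\pt:=\Spec k$ one gets the virtual fundamental class $[X]\in\CH_{\delta}(X)$.

\smallskip

(b) Let $c=(c_0,c_1):C\to A\times A$ be a correspondence of stacks, and put $\Fix(c):=C\times_{A\times A}A$. A {\em cohomological correspondence} of degree $n$ on $K\in\Shv(A)$, supported on $c$, is a morphism $u:c_0^*K\tw{n}\to c_1^!K$. If $K$ is constructible, the Lefschetz--Verdier construction produces its {\em trace}
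\[
\Tr(u)\in\CH_n(\Fix(c))
\]
(see \cite[Section~6.1]{FK} and Section~\ref{E:trace} below).

\smallskip

(c) If $c_1$ is quasi-smooth of relative dimension $\delta$, then $[c_1]$ is a cohomological correspondence of degree $\delta$ on $\one_A$.
\end{Emp}

\begin{Emp} \label{E:conj}
{\bf The Trace Conjecture.} Let $k=\fq$, and let $\Fr$ denote the $q$-Frobenius of a stack.

\smallskip

(a) The {\em Frobenius twist} of $c$ is $c^{(1)}:=(\Fr\circ c_0,c_1)$, and its stack of fixed points is denoted $\Sht(c)$. The canonical isomorphism $\Fr^*K\simeq K$ allows one to view a cohomological correspondence $u$ supported on $c$ as one supported on $c^{(1)}$. The trace of the latter is denoted $\Tr^{\Sht}(u)\in\CH_n(\Sht(c))$.

\smallskip

(b) If $c_1$ is quasi-smooth of relative dimension $\delta$, then $\Sht(c)$ is quasi-smooth of dimension $\delta$, however singular $A$ may be. Thus $\CH_\delta(\Sht(c))$ contains two natural elements, $\Tr^{\Sht}([c_1])$ and $[\Sht(c)]$.

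\smallskip

(c) In the theory of higher theta series of Feng, Yun and Zhang \cite{FYZ1,FYZ2}, $A$ is a derived Hitchin stack, $c$ is a Hecke correspondence, and $\Sht(c)$ is a derived special cycle. Their {\em Trace Conjecture} (see the survey \cite{FH}) predicts that in this situation the two elements of part~(b) coincide. The classes $[\Sht(c)]$ are the Fourier coefficients of higher theta series, and the conjecture expresses them in terms of sheaves.
\end{Emp}

We prove this equality for every correspondence.

\begin{Thm} \label{T:trace}
Let $c:C\to A\times A$ be a correspondence of stacks over $\fq$ such that $c_1$ is quasi-smooth of relative dimension $\delta$. Then
\[
\Tr^{\Sht}([c_1])=[\Sht(c)]\quad\text{in }\CH_\delta(\Sht(c)).
\]
In particular, the Trace Conjecture holds (see Corollary~\ref{C:hitchin}).
\end{Thm}

\begin{Emp} \label{E:intropb}
{\bf Pullbacks.} Theorem~\ref{T:trace} is a special case of a functoriality property of traces. Let $k$ be any perfect field, and let $[f]=(f,g):c\to d$ be a morphism of correspondences, that is, a commutative diagram
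\begin{equation} \label{Eq:morph}
\begin{CD}
A @<c_0<< C @>c_1>> A\\
@VfVV @VgVV @VVfV\\
B @<d_0<< D @>d_1>> B.
\end{CD}
\end{equation}
It induces a morphism $g_\Dt:\Fix(c)\to\Fix(d)$.

\smallskip

(a) Following \cite{FYZ2}, we call $[f]$ {\em pullable of defect $\delta$} if the morphism $a:C\to D\times_BA$, defined by the right square, is quasi-smooth of relative dimension $\delta$. A cohomological correspondence $u$ of degree $n$ on $K\in\Shv(B)$ then has a pullback $[f]^*u$, which is a cohomological correspondence of degree $n+\delta$ on $f^*K$ (see Section~\ref{E:pb}).

\smallskip

(b) We call $[f]$ {\em infinitesimally contracting} if the map of relative cotangent complexes $dc_0:c_0^*\LL_{A/B}\to\LL_{C/D}$, defined by the left square, is null-homotopic.
\end{Emp}

\begin{Thm} \label{T:main}
Let $[f]:c\to d$ be pullable of defect $\delta$ and infinitesimally contracting.

\smallskip

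\noindent{\em (a)} The morphism $g_\Dt$ is quasi-smooth of relative dimension $\delta$.

\smallskip

\noindent{\em (b)} For every constructible $K\in\Shv(B)$ and every $u:d_0^*K\tw{n}\to d_1^!K$, we have
\[
\Tr([f]^*u)=g_\Dt^!\Tr(u)\quad\text{in }\CH_{n+\delta}(\Fix(c)).
\]
\end{Thm}

After a Frobenius twist the second hypothesis is automatic.

\begin{Cor} \label{C:frob}
Let $[f]:c\to d$ be a pullable morphism of correspondences over $\fq$. Then the induced morphism $\Sht(g):\Sht(c)\to\Sht(d)$ is quasi-smooth, and for all $K$ and $u$ as above we have
\[
\Tr^{\Sht}([f]^*u)=\Sht(g)^!\Tr^{\Sht}(u).
\]
\end{Cor}

\begin{Emp}
{\bf Remarks.}

\smallskip

(a) The same statements hold for $\ell$-adic sheaves and Borel--Moore homology, and we prove the two versions together. We do not treat integral coefficients.

\smallskip

(b) For {\em smooth} $f$, traces commute with pullbacks without any contraction hypothesis: see \cite[Proposition~4.5.4]{FYZ2} and \cite{GV} for $\ell$-adic sheaves, and \cite[Proposition~6.2.2]{FK} for motives. This gives Theorem~\ref{T:trace} when $A$ is smooth (see \cite[Section~6]{FK}). Derived Hitchin stacks are in general neither smooth nor classical. A proof of the Trace Conjecture for Hitchin stacks of low corank has been announced in \cite{FYZ3}, as an input to the modularity of higher theta series.\footnote{We quote this announcement from memory and have not compared the arguments. Nothing below depends on it.}

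\smallskip

(c) When $f$ is a {\em closed embedding} and the right square of \eqref{Eq:morph} is {\em Cartesian}, Theorem~\ref{T:main}(b) is a case of Varshavsky's theorem on contracting correspondences \cite[Theorem~2.1.3]{Va}. That theorem was extended to Artin stacks by Gaitsgory and Varshavsky \cite{GV}, and to motives by Jin \cite{Ji} and by Feng and Khan \cite[Section~7]{FK}. We take from \cite{Va,GV} the technique of deforming a correspondence to the normal cone, where one of its legs falls into the zero section.

\smallskip

(d) Locally one can extend $c$ to a correspondence on a smooth scheme containing $A$, and then combine the results of parts (b) and (c). This does not prove Theorem~\ref{T:trace}: the dimension of $\Sht(c)$ usually exceeds $\delta$, so elements of $\CH_\delta(\Sht(c))$ are not determined locally.
\end{Emp}

\begin{Emp}
{\bf Strategy of the proof.} Instead of embedding $A$ into a smooth stack, we deform the morphisms $f$ and $g$ themselves to their derived normal bundles.

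\smallskip

(i) This gives a correspondence $\wt{c}$ over $\BA^1$, which is equal to $d$ away from $0$. In the case of Theorem~\ref{T:trace}, its general fiber is the trivial correspondence on a point.

\smallskip

(ii) The pullback of $K$ to the deformation space is not locally acyclic over $\BA^1$, so the usual definition of a relative trace does not apply. We show that the K\"unneth morphism which enters this definition nevertheless becomes invertible after $!$-pullback along $\wt{c}$. The reason is that the left leg of the special fiber factors through the zero section.

\smallskip

(iii) Hence a relative trace exists, and its value at $0$ is determined by its restriction to $\Gm$, that is, by $\Tr(u)$.

\smallskip

(iv) By cyclic invariance of traces, the value at $0$ is the pullback of $\Tr([f]^*u)$ to a vector bundle stack over $\Fix(c)$. Homotopy invariance concludes the argument.
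\end{Emp}

\begin{Emp}
{\bf Plan of the paper.} Section~\ref{S:sheaves} collects the facts about sheaves that we use. In Section~\ref{S:traces} we define relative traces and treat two formal cases of pullbacks.

In Section~\ref{S:frob} we derive the applications of Theorem~\ref{T:main}.

In Section~\ref{S:def} we reduce Theorem~\ref{T:main} to the assertion in (ii) above. This assertion is deduced in Section~\ref{S:adm} from a vanishing result, which is proved in Section~\ref{S:van}.

Appendix~\ref{S:app} describes the local structure of deformation spaces.
\end{Emp}

\section{Sheaves and Gysin maps} \label{S:sheaves}

From now on $\Shv(X)$ denotes either the category of rational motivic sheaves (see \cite[Appendix~A]{Kh} and \cite[Section~3]{FK}), or the category of $\Ql$-sheaves with $\ell\ne\on{char}k$ (see \cite{LiZ}). The letter $T$ stands for one of the schemes $\pt$, $\Gm$, $\BA^1$. For a stack $X$ over $\BA^1$, we write $X_s$ for its fiber at $0$ and $X_\eta$ for its restriction to $\Gm$, and similarly for sheaves and morphisms.

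\begin{Emp} \label{E:six}
{\bf The six operations.}

\smallskip

(a) We use freely base change and the projection formula for $!$-pushforwards, localization triangles, smooth base change and purity for smooth morphisms. Pullback along a smooth covering is conservative, and $\Shv(X)$ depends only on the classical truncation of $X$. If $\pi$ is the projection of a vector bundle stack, then $\pi^*$ is fully faithful ({\em homotopy invariance}).

\smallskip

(b) An object of $\Shv(X)$ is {\em constructible} if its pullbacks to all smooth affine charts are. On separated schemes of finite type over $k$, the six operations preserve constructible objects, and Verdier duality $\DD$ is an anti-involution on them which exchanges $*$- and $!$-operations (see \cite[Section~15.2]{CD}).

\smallskip

(c) Let $h:X'\to X$ be a morphism of such schemes, let $Y$ be another one, and let $K\in\Shv(X)$ and $L\in\Shv(Y)$ be constructible. Then the natural morphisms
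\begin{gather*}
\DD K\boxtimes L\to\cHom(\pr_0^*K,\pr_1^!L),\qquad \DD K\boxtimes\DD L\to\DD(K\boxtimes L),\\
h^!K\boxtimes L\to(h\times\Id)^!(K\boxtimes L)
\end{gather*}
are isomorphisms (see \cite[Section~2]{JY} and \cite[Sections~1--3]{Il1}). Here $\pr_0,\pr_1$ are the projections.
\end{Emp}

\begin{Emp} \label{E:mu}
{\bf The relative K\"unneth morphism.} Let $p_X:X\to T$ and $p_Y:Y\to T$ be stacks over $T$, and let $K\in\Shv(X)$ and $L\in\Shv(Y)$.

\smallskip

(a) Put $\DD_TK:=\cHom(K,p_X^!\one_T)$, and let $\ev:p_{X!}(\DD_TK\otimes K)\to\one_T$ be the evaluation. We denote by
\[
\mu_{K,L}:\DD_TK\boxtimes_TL\lra\cHom(\pr_0^*K,\pr_1^!L)
\]
the morphism on $X\times_TY$ which is adjoint to
\[
\pr_{1!}\bigl((\DD_TK\otimes K)\boxtimes_TL\bigr)\simeq p_Y^*p_{X!}(\DD_TK\otimes K)\otimes L\overset{\ev}{\lra}L.
\]

(b) The formation of $\mu_{K,L}$ is exact in $K$, and commutes with smooth pullbacks in $X$ and in $Y$. For a closed embedding $\zeta:X'\to X$, we have $\mu_{\zeta_*K',L}\simeq(\zeta\times\Id)_*\mu_{K',L}$.

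\smallskip

(c) Suppose that $X=X_0\times T$, that $K$ is the pullback of a constructible $K_0\in\Shv(X_0)$, and that $L$ is constructible. Then $\mu_{K,L}$ is the absolute K\"unneth morphism $\mu_{K_0,L}$ on $X_0\times Y$. By part~(b) and Section~\ref{E:six}(c), it is an isomorphism.
\end{Emp}

\begin{Emp} \label{E:gysin}
{\bf Gysin maps.}

\smallskip

(a) For a stack $X$ over $T$ we put $H_n(X/T):=\Hom(p_{X!}\one_X\tw{n},\one_T)$. Thus in the motivic case $H_n(X/\pt)=\CH_n(X)$. Every morphism $T'\to T$ induces, by $*$-pullback, a base change map $H_n(X/T)\to H_n(X_{T'}/T')$.

\smallskip

(b) For a quasi-smooth $a:X\to Y$ of relative dimension $\delta$, we view $[a]$ as a morphism $a_!\one_X\tw{\delta}\to\one_Y$. These classes are compatible with compositions and with arbitrary base change, and for smooth $a$ the class $[a]$ corresponds to the purity isomorphism (see \cite[Construction~3.6, Theorems~3.12 and 3.13]{Kh}).

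\smallskip

(c) If $a$ is a morphism over $T$, then precomposition with $p_{Y!}[a]$ defines
\[
a^!:H_n(Y/T)\to H_{n+\delta}(X/T).
\]
By part~(b), these maps are compatible with compositions and with base change in $T$. If $a$ is the projection of a vector bundle stack, then $a^!$ is bijective by homotopy invariance.
\end{Emp}

\begin{Lem} \label{L:spec}
Let $X$ be a stack over $\BA^1$. If two elements of $H_n(X/\BA^1)$ have the same image in $H_n(X_\eta/\Gm)$, then they have the same image in $H_n(X_s/\pt)$.
\end{Lem}

\begin{proof}
Let $i:\{0\}\to\BA^1$ and $j:\Gm\to\BA^1$ be the inclusions, and let $\tau:p_{X!}\one\tw{n}\to\one$ be the difference of the two elements. Its composition with $\one\to j_*\one$ vanishes, so $\tau$ factors through $i_*i^!\one$. Hence $i^*\tau$ factors through the natural map $i^!\one\to i^*\one$. This map is the Euler class of a trivial line bundle, and so it is zero.
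\end{proof}

\section{Correspondences and relative traces} \label{S:traces}

Relative traces are usually defined for locally acyclic sheaves (see \cite{LuZ}). We need them under a weaker assumption.

\begin{Emp} \label{E:pres}
{\bf Presentations.} Let $p:A\to T$ be a stack over $T$, let $c:C\to A\times_TA$ be a correspondence, and let $\Fix(c)$ be its fiber product with the diagonal $\Dt:A\to A\times_TA$. Let $K\in\Shv(A)$.

\smallskip

(a) By adjunction and the projection formula, a cohomological correspondence $u$ of degree $n$ on $K$ can be written in either of the forms
\[
c_{1!}c_0^*K\tw{n}\to K,\qquad c_!\one\tw{n}\to\cHom(\pr_0^*K,\pr_1^!K).
\]

(b) A {\em presentation} of $u$ is a triple $(M,e,v)$, where
\[
M\in\Shv(A),\qquad e:p_!(M\otimes K)\to\one_T,\qquad v:c_!\one\tw{n}\to M\boxtimes_TK,
\]
such that $u$ is equal to the composition
\begin{align*}
c_{1!}c_0^*K\tw{n}\simeq\pr_{1!}(c_!\one\tw{n}\otimes\pr_0^*K)&\overset{v}{\lra}\pr_{1!}\bigl((M\otimes K)\boxtimes_TK\bigr)\\
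&\simeq p^*p_!(M\otimes K)\otimes K\overset{e}{\lra}K.
\end{align*}
The {\em class} of the presentation is the element of $H_n(\Fix(c)/T)$ given by
\[
p_{\Fix(c)!}\one\tw{n}\simeq p_!\Dt^*c_!\one\tw{n}\overset{v}{\lra}p_!(M\otimes K)\overset{e}{\lra}\one_T.
\]

(c) These formulas involve only tensor products, $*$-pullbacks and $!$-pushforwards. Therefore the pullback of $(M,e,v)$ along $T'\to T$ is a presentation of the base change $u_{T'}$ of $u$, and its class is the base change of the class of $(M,e,v)$.

\smallskip

(d) The morphism $e$ amounts to a morphism $M\to\DD_TK$. Composing $v$ with it, we obtain a presentation of the form $(\DD_TK,\ev,v')$ with the same class. By the definition of $\mu_{K,K}$, presentations of this form are exactly the lifts of $u:c_!\one\tw{n}\to\cHom(\pr_0^*K,\pr_1^!K)$ along $\mu_{K,K}$.
\end{Emp}

\begin{Emp} \label{E:trace}
{\bf Relative traces.}

\smallskip

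(a) We call the pair $(c,K)$ {\em admissible} if $c^!\mu_{K,K}$ is an isomorphism. In this case every $u$ has a unique lift along $\mu_{K,K}$. By Section~\ref{E:pres}(d), presentations of $u$ exist and all have the same class, which we denote by
\[
\Tr(u)\in H_n(\Fix(c)/T).
\]

(b) If $T=\pt$ and $K$ is constructible, then $(c,K)$ is admissible by Section~\ref{E:mu}(c). The element $\Tr(u)$ is then the image of $u$ under
\[
c^!\cHom(\pr_0^*K,\pr_1^!K)\simeq c^!(\DD K\boxtimes K)\to c^!\Dt_*\om_A,
\]
so it is the usual trace of \cite{Il1,Va,FYZ2,FK}. The constant families obtained from $(c,K)$ by base change are admissible for the same reason.

\smallskip

(c) If both $(c,K)$ and its base change to $T'$ are admissible, then $\Tr(u_{T'})$ is the base change of $\Tr(u)$, by Section~\ref{E:pres}(c).
\end{Emp}

\begin{Emp} \label{E:pb}
{\bf Pullbacks.} Let $[f]=(f,g):c\to d$ be a pullable morphism of correspondences over $T$, of defect $\delta$.

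\smallskip

(a) Let $d_1':D\times_BA\to A$ and $f':D\times_BA\to D$ be the projections. Thus $c_1=d'_1\circ a$ and $f\circ c_0\simeq d_0\circ f'\circ a$. For $u:d_{1!}d_0^*K\tw{n}\to K$, the pullback $[f]^*u$ is the composition
\begin{align*}
c_{1!}c_0^*f^*K\tw{n+\delta}\simeq d'_{1!}\bigl(a_!\one\tw{\delta}\otimes f'^*d_0^*K\bigr)\tw{n}&\overset{[a]}{\lra}d'_{1!}f'^*d_0^*K\tw{n}\\
&\simeq f^*d_{1!}d_0^*K\tw{n}\overset{u}{\lra}f^*K.
\end{align*}
This is the adjoint form of the definition in \cite[Section~4]{FYZ2} and \cite[Section~4]{FK}.

\smallskip

(b) For a composition of two pullable morphisms, the morphism $a$ is the composition of that of the first with a base change of that of the second. By Section~\ref{E:gysin}(b), pullbacks are therefore compatible with compositions. They are also compatible with base change in $T$.

\smallskip

(c) Let $T=\pt$. We call a pullable morphism $[f]$ of defect $\delta$ {\em good} if it satisfies both conclusions of Theorem~\ref{T:main}. A composition of good morphisms is good.
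\end{Emp}

Part (b) of the next lemma is a form of the cyclic invariance of traces (compare \cite{LuZ}).

\begin{Lem} \label{L:good}
{\em (a)} Let $c:C\to A\times A$ be a correspondence, and let $\pi:C'\to C$ be quasi-smooth. Then $(\Id_A,\pi):c\circ\pi\to c$ is good.

\smallskip

\noindent{\em (b)} Let $z:A\to N$ and $b:D\to A$ be morphisms of stacks, and let $d=(z\circ b,d_1):D\to N\times N$ be a correspondence. Put $C:=D\times_{d_1,N}A$, let $\iota:C\to D$ be the projection, and let $c:=(b\circ\iota,\pr_A):C\to A\times A$. Then $(z,\iota):c\to d$ is good.
\end{Lem}

\begin{proof}
(a) The morphism $\pi_\Dt$ is a base change of $\pi$. If $(M,e,v)$ is a presentation of $u$, then $(M,e,v\circ c_![\pi])$ is a presentation of its pullback. Since the restriction of $[\pi]$ to $\Fix(c)$ is $[\pi_\Dt]$, the class of the second presentation is $\pi_\Dt^!\Tr(u)$.

\smallskip

(b) The right square of $(z,\iota)$ is Cartesian, so this morphism is pullable of defect zero. Put $\bar{d}:=(b,d_1):D\to A\times N$. Then $d=(z\times\Id)\circ\bar{d}$, while $c$ is the base change of $\bar{d}$ along $\Id\times z$. The graph $\Gamma:=(\Id,z):A\to A\times N$ is the base change of $\Dt_N$ along $z\times\Id$, and it is also equal to $(\Id\times z)\circ\Dt_A$. Hence both $\Fix(d)$ and $\Fix(c)$ are identified with the fiber product of $\bar{d}$ and $\Gamma$, and $\iota_\Dt$ becomes the identity.

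Let $L\in\Shv(N)$ be constructible, put $K:=z^*L$, and let $u:d_{1!}b^*K\tw{n}\to L$. Since $\mu_{K,L}$ is an isomorphism, $u$ comes from a morphism
\[
w:\bar{d}_!\one\tw{n}\to\DD K\boxtimes L.
\]
Let $e$ be the composition $p_{N!}(z_!\DD K\otimes L)\simeq p_{A!}(\DD K\otimes K)\overset{\ev}{\lra}\one$. By the projection formula, $(z_!\DD K,e,(z\times\Id)_!w)$ is a presentation of $u$. By base change, $(\DD K,\ev,(\Id\times z)^*w)$ is a presentation of the pullback of $u$. The two descriptions of $\Gamma$ show that both presentations have class $\ev\circ\, p_{A!}\Gamma^*(w)$.
\end{proof}

\section{The case of Frobenius, and special cycles} \label{S:frob}

In this section $k=\fq$, and we take Theorem~\ref{T:main} for granted. The following fact is well known.

\begin{Lem} \label{L:dfrob}
For every morphism of stacks $A\to B$, the map $\Fr^*\LL_{A/B}\to\LL_{A/B}$ induced by the Frobenius endomorphisms of $A$ and $B$ is null-homotopic.
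\end{Lem}

\begin{proof}
Let $R$ be a derived $\fq$-algebra and $M$ a connective $R$-module. The Frobenius of the trivial square-zero extension $R\oplus M$ factors as
\[
R\oplus M\to R\overset{\Fr}{\lra}R\to R\oplus M,
\]
functorially in $(R,M)$ and compatibly with the projections to $R$. Indeed, this is an equality of homomorphisms when $R$ is a polynomial algebra and $M$ is free of finite rank, and the general case follows by passing to sifted colimits. For $x\in A(R)$, it follows that the induced map $\on{Maps}(x^*\LL_{A/B},M)\to\on{Maps}(x^*\Fr^*\LL_{A/B},M)$ is null-homotopic, functorially in $(R,x,M)$.
\end{proof}

\begin{Emp}
\begin{proof}[Proof of Corollary~\ref{C:frob} and Theorem~\ref{T:trace}]
A pullable morphism $c\to d$ induces a morphism $c^{(1)}\to d^{(1)}$ with the same right square. The latter is infinitesimally contracting by Lemma~\ref{L:dfrob}. Since the isomorphism $\Fr^*K\simeq K$ commutes with pullbacks, Corollary~\ref{C:frob} follows from Theorem~\ref{T:main}.

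For Theorem~\ref{T:trace}, take $B=D=\pt$, $K=\one$ and $u=\Id$. Then $a=c_1$, $[f]^*u=[c_1]$ and $\Tr^{\Sht}(u)=1$, while $\Sht(g)^!(1)=[\Sht(c)]$.
\end{proof}
\end{Emp}

\begin{Emp} \label{E:hitchin}
{\bf Derived Hitchin stacks.} We recall the setting of \cite{FYZ1}. Let $q$ be odd, let $X'\to X$ be an \'etale double cover of smooth projective curves over $\fq$, and let $\CE$ be a vector bundle of rank $m$ on $X'$.

\smallskip

(a) Let $\Bun$ be the stack of Hermitian bundles $\CF$ of rank $n$ on $X'$. The Hecke stack $\Hk^1$ classifies a point of $X'$ and a modification of Hermitian bundles $\CF_0\supset\CF^\flat\subset\CF_1$, whose two quotients have length one and are supported at this point and at its conjugate. Both projections $\Hk^1\to\Bun$ are smooth of relative dimension $n$.

\smallskip

(b) The {\em derived Hitchin stack} $f:\CM\to\Bun$ is the total space of the perfect complex $\on{RHom}(\CE,\CF)$. The total space $\Hk^1_\CM\to\Hk^1$ of $\on{RHom}(\CE,\CF^\flat)$ is a correspondence on $\CM$. Composing these correspondences with themselves, we obtain $r$-fold composites $\Hk^r$ and
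\[
h=(h_0,h_r):\Hk^r_\CM\to\CM\times\CM,
\]
together with a morphism of correspondences $[f]$ from $\Hk^r_\CM$ to $\Hk^r$.

\smallskip

(c) The morphism $\Hk^1_\CM\to\Hk^1\times_{\Bun}\CM$ is the derived zero locus of a section of the vector bundle $\Hom(\CE,\CF_1/\CF^\flat)$ of rank $m$. Hence $[f]$ is pullable of defect $-rm$, and $h_r$ is quasi-smooth of relative dimension $r(n-m)$.

\smallskip

(d) The stack $\CZ^r_\CE:=\Sht(h)$ is the {\em derived special cycle}. It is a disjoint union of pieces indexed by the Hermitian forms on $\CE$, singular ones included, and it comes with a morphism $\zeta$ to the stack $\Sht^r_{U(n)}$ of Hermitian shtukas.
\end{Emp}

Theorem~\ref{T:trace} and Corollary~\ref{C:frob} now give the following result, whose first part is the Trace Conjecture.

\begin{Cor} \label{C:hitchin}
{\em (a)} For all $m$, $n$, $r$ and $\CE$, we have
\[
\Tr^{\Sht}([h_r])=[\CZ^r_\CE]\quad\text{in }\CH_{r(n-m)}(\CZ^r_\CE).
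\]

\noindent{\em (b)} For every cohomological correspondence $u$ on a constructible object of $\Shv(\Bun)$, supported on $\Hk^r$, we have $\Tr^{\Sht}([f]^*u)=\zeta^!\Tr^{\Sht}(u)$.
\end{Cor}

The same argument applies when $\CE$ is allowed to vary in moduli. We also record a numerical consequence.

\begin{Cor}
Let $c:C\to A\times A$ be a correspondence of proper derived schemes over $\fq$ such that $c_1$ is quasi-smooth of relative dimension zero. Let $c_{1*}$ be the map on cohomology defined by $[c_1]$. Then for every $e\geq1$ we have
\[
\sum_i(-1)^i\Tr\bigl(c_{1*}\circ c_0^*\circ(\Fr^e)^*,\,H^i(A_{\overline{\mathbb{F}}_q},\Ql)\bigr)=\deg\,[\Fix(\Fr^e\circ c_0,c_1)].
\]
\end{Cor}

\begin{proof}
By the Lefschetz--Verdier formula \cite[Corollaire~4.7]{Il1}, the left hand side is the degree of the trace of $[c_1]$, viewed as supported on $(\Fr^e\circ c_0,c_1)$. Now apply the $\ell$-adic version of Theorem~\ref{T:trace} to $(\Fr^{e-1}\circ c_0,c_1)$.
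\end{proof}

\section{Deformation to the normal bundle, and proof of Theorem~\ref{T:main}} \label{S:def}

\begin{Emp} \label{E:def}
{\bf Deformation spaces.} Let $t$ be the coordinate on $\BA^1$. For a derived $k[t]$-algebra $R$, we put $R\mm t:=R\otimes_{k[t]}k$. Let $X\to Y$ be a morphism of stacks.

\smallskip

(a) The {\em deformation to the normal bundle} is the functor over $Y\times\BA^1$ given by
\[
\Df(X/Y)(R):=Y(R)\times_{Y(R\mm t)}X(R\mm t).
\]
By a theorem of Hekking, Khan and Rydh \cite{HKR}, it is a derived Artin stack. The formula shows that it commutes with filtered colimits of $n$-truncated algebras for each $n$, so it is locally almost of finite type.

\smallskip

(b) By definition, $\Df$ is a functor from morphisms of stacks to stacks over $\BA^1$, and it preserves finite limits. We have
\[
\Df(Y/Y)=Y\times\BA^1,\qquad\Df(X\times_YY'/Y')=\Df(X/Y)\times_YY'.
\]
In particular, there is a natural morphism $X\times\BA^1=\Df(X/X)\to\Df(X/Y)$.

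\smallskip

(c) If $t$ is invertible in $R$, then $R\mm t=0$. Thus $\Df(X/Y)_\eta=Y\times\Gm$. Over $t=0$ we have $R\mm t=R\oplus R[1]$. Thus $\Df(X/Y)_s$ is the {\em normal bundle} $N(X/Y)$, which classifies points $x\in X(R)$ together with a map $x^*\LL_{X/Y}\to R[1]$. The morphism $N(X/Y)\to Y$ factors through the projection to $X$, and $X=N(X/X)\to N(X/Y)$ is the zero section. If $X\to Y$ is quasi-smooth, then $N(X/Y)$ is a vector bundle stack over $X$.
\end{Emp}

The next lemma is proved in Appendix~\ref{S:app}.

\begin{Lem} \label{L:def}
{\em (a)} If a morphism $X\to X'$ over $Y$ is quasi-smooth (resp. smooth), then $\Df(X/Y)\to\Df(X'/Y)$ is quasi-smooth (resp. smooth) of relative dimension zero.

\smallskip

\noindent{\em (b)} For every $X\to Y$, the stack $X$ has a smooth covering by affine derived schemes $Z$, each of which is part of a morphism of arrows $(Z\to P)\to(X\to Y)$ with $P$ affine, such that:

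\smallskip

{\em (i)} the morphism $\Df(Z/P)\to\Df(X/Y)$ is smooth;

{\em (ii)} on classical truncations, $Z$ is the zero locus of a morphism $\phi:P\to\BA^m$, and $\Df(Z/P)$ is a closed subscheme of
\[
\{(x,\xi,t)\in P\times\BA^m\times\BA^1\mid\phi(x)=t\xi\},
\]
in which $Z\times\BA^1$ is the locus $\xi=0$.
\end{Lem}

\begin{Emp} \label{E:defcorr}
{\bf Deformation of correspondences.} Let $[f]=(f,g):c\to d$ be as in Theorem~\ref{T:main}.

\smallskip

(a) Put $\wt{A}:=\Df(A/B)$ and $\wt{C}:=\Df(C/D)$. The two squares of \eqref{Eq:morph} define a correspondence
\[
\wt{c}:\wt{C}\to\wt{A}\times_{\BA^1}\wt{A},
\]
with a morphism $[\wt{f}]=(\wt{f},\wt{g}):\wt{c}\to d_{\BA^1}$ to the constant family. This morphism is an isomorphism over $\Gm$.

\smallskip

(b) The morphism $\wt{C}\to D\times_B\wt{A}=\Df(D\times_BA/D)$ is induced by $a$. So, by Lemma~\ref{L:def}(a), $[\wt{f}]$ is pullable of defect zero. Since $\Df$ preserves finite limits, we have
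\[
\Fix(\wt{c})=\Df(\Fix(c)/\Fix(d)).
\]

(c) Let $\pi_A:N(A/B)\to A$ and $\pi_C:N(C/D)\to C$ be the projections, and let $z:A\to N(A/B)$ be the zero section. The special fiber of $[\wt{f}]$ is $[f]\circ(\pi_A,\pi_C)$. The left leg $(\wt{c}_0)_s:N(C/D)\to N(A/B)$ is given by precomposition with $dc_0$. Hence a null-homotopy of $dc_0$, which we fix, gives a homotopy
\begin{equation} \label{Eq:zero}
(\wt{c}_0)_s\simeq z\circ c_0\circ\pi_C
\end{equation}
of morphisms over $A$.
\end{Emp}

The main point of the argument is the following assertion. We postpone its proof to Section~\ref{S:adm}.

\begin{Prop} \label{P:adm}
Let $K\in\Shv(B)$ be constructible, and let $\wt{K}$ be its pullback to $\wt{A}$. Then the pair $(\wt{c},\wt{K})$ is admissible.
\end{Prop}

\begin{Emp}
\begin{proof}[Proof of Theorem~\ref{T:main} assuming Proposition~\ref{P:adm}]
\hfill

\smallskip

{\bf Step 1.} We prove part (a). The morphism $g_\Dt$ is the fiber product of $g$ and $f$ over $f\times f$. Therefore its cotangent complex is the cone of
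\[
dc_1-dc_0:\LL_{A/B}|_{\Fix(c)}\to\LL_{C/D}|_{\Fix(c)}.
\]
The map $dc_0$ is null-homotopic, and the cone of $dc_1$ is the cotangent complex $\LL_a$ of $a$. Hence $\LL_{g_\Dt}\simeq\LL_a|_{\Fix(c)}$, and $g_\Dt$ is quasi-smooth of relative dimension $\delta$.

\smallskip

{\bf Step 2.} The special fiber $[\wt{f}_s]:\wt{c}_s\to d$ is good.

Indeed, by Step~1, Section~\ref{E:defcorr}(b) and Lemma~\ref{L:def}(a), the morphism $\wt{g}_\Dt:\Fix(\wt{c})\to\Fix(d)\times\BA^1$ is quasi-smooth of relative dimension zero. Let $K$ and $u$ be as in the theorem. Proposition~\ref{P:adm} allows us to form the first of the two classes
\[
\Tr\bigl([\wt{f}]^*u_{\BA^1}\bigr),\quad\wt{g}_\Dt^{\,!}\Tr(u_{\BA^1})\quad\in H_n(\Fix(\wt{c})/\BA^1).
\]
The base changes of $(\wt{c},\wt{K})$ to $\Gm$ and to $0$ are admissible by Section~\ref{E:trace}(b). So the formation of both classes commutes with these base changes (see Sections~\ref{E:gysin}(c), \ref{E:trace}(c) and \ref{E:pb}(b)). Over $\Gm$ the classes agree, because $[\wt{f}]$ is an isomorphism there. By Lemma~\ref{L:spec} they agree at $0$, which means that
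\[
\Tr([\wt{f}_s]^*u)=(\wt{g}_s)_\Dt^!\Tr(u).
\]

{\bf Step 3.} Let $\pi:C':=N(C/D\times_BA)\to C$ be the normal bundle of $a$. The morphism $[f]\circ(\Id_A,\pi):c\circ\pi\to d$ is good.

To see this, we use \eqref{Eq:zero} to apply Lemma~\ref{L:good}(b) to the correspondence $\wt{c}_s$, with $b=c_0\circ\pi_C$. Since $N$ preserves fiber products, we have
\[
N(C/D)\times_{N(A/B)}A=N(C/D)\times_{N(A/B)}N(A/A)\simeq C',
\]
and the resulting correspondence on $A$ is $c\circ\pi$. So the lemma provides a good morphism $(z,\iota):c\circ\pi\to\wt{c}_s$. As \eqref{Eq:zero} is a homotopy over $A$, we have $(\pi_A,\pi_C)\circ(z,\iota)\simeq(\Id_A,\pi)$ as morphisms of correspondences. Thus
\[
[f]\circ(\Id_A,\pi)\simeq[\wt{f}_s]\circ(z,\iota)
\]
is a composition of good morphisms.

\smallskip

{\bf Step 4.} Combining Lemma~\ref{L:good}(a) with Step~3, we get
\[
\pi_\Dt^!\Tr([f]^*u)=\Tr\bigl((\Id_A,\pi)^*[f]^*u\bigr)=\pi_\Dt^!\,g_\Dt^!\Tr(u).
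\]
Since $a$ is quasi-smooth, $\pi$ and its base change $\pi_\Dt$ are projections of vector bundle stacks. Hence $\pi_\Dt^!$ is injective, and part (b) follows.
\end{proof}
\end{Emp}

\section{Proof of Proposition~\ref{P:adm}} \label{S:adm}

The cone of the K\"unneth morphism measures the failure of local acyclicity (compare \cite{LuZ,YZ}). We will show that on a deformation space this failure is not seen along the zero section.

\begin{Emp} \label{E:setup}
{\bf Set-up.} Let $P$ and $Y$ be classical separated schemes of finite type over $k$, equipped with morphisms $\phi:P\to\BA^m$ and $t:Y\to\BA^1$. Put $Z:=\phi^{-1}(0)$, and let $\nu:P\smallsetminus Z\to P$ be the inclusion. Consider the scheme
\[
V:=\{(x,y,\xi)\in P\times Y\times\BA^m\mid\phi(x)=t(y)\xi\}.
\]
Let $J:P\times Y_\eta\to V$ be the open embedding of the locus $t\neq0$, and let $\sigma:Z\times Y_s\to V$ be the closed embedding of the locus $\xi=0$, $t=0$.
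\end{Emp}

We will use the following two-variable form of Verdier's theorem on specialization to the normal cone (see \cite{Ve}, \cite[Proposition~1.4.2]{Va}, and \cite{Ji} for motives). It is established in Section~\ref{S:van}.

\begin{Prop} \label{P:van}
Assume that $P$ and $Y$ are affine. Then for all constructible $G\in\Shv(P\smallsetminus Z)$ and $F\in\Shv(Y_\eta)$, we have
\[
\sigma^*J_*(\nu_!G\boxtimes F)=0.
\]
\end{Prop}

\begin{Emp} \label{E:dual}
{\bf Remarks.} (a) The functor $\sigma^*J_*$ does not change if $V$ is replaced by a closed subscheme containing the images of $J$ and $\sigma$.

\smallskip

(b) Applying Verdier duality and Section~\ref{E:six}(c), and replacing $F$ by $\DD F$, we can restate the proposition as $\sigma^!J_!(\DD(\nu_!G)\boxtimes F)=0$.
\end{Emp}

\begin{Emp}
\begin{proof}[Proof of Proposition~\ref{P:adm} assuming Proposition~\ref{P:van}]
Let $Q$ be the cone of $\mu_{\wt{K},\wt{K}}$. We have to show that $\wt{c}^{\,!}Q=0$.

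\smallskip

{\bf Step 1.} By Section~\ref{E:mu}(c), we have $Q_\eta=0$. So it suffices to show that the $!$-pullback of $Q$ to $\wt{C}_s$ vanishes. By \eqref{Eq:zero}, the morphism $\wt{C}_s\to\wt{A}\times_{\BA^1}\wt{A}$ factors through
\[
A\times\wt{A}_s\overset{z\times\Id}{\lra}\wt{A}_s\times\wt{A}_s\lra\wt{A}\times_{\BA^1}\wt{A}.
\]
Thus it is enough to prove that the $!$-pullback of $Q$ to $A\times\wt{A}_s$ vanishes.

\smallskip

{\bf Step 2.} Let $Z\to P$ be one of the charts provided by Lemma~\ref{L:def}(b) for $A\to B$, and put $W:=\Df(Z/P)$. Let $Y\to\wt{A}$ be a smooth morphism with $Y$ affine. The stacks $Z\times Y_s$ form a smooth covering of $A\times\wt{A}_s$, and the morphism $W\times_{\BA^1}Y\to\wt{A}\times_{\BA^1}\wt{A}$ is smooth.

We now pass to classical truncations. In the notation of Section~\ref{E:setup}, $W\times_{\BA^1}Y$ is a closed subscheme of $V$ containing the images of $J$ and $\sigma$, and we regard $J$ and $\sigma$ as morphisms to it. Let $K_P$, $K_W$ and $L$ be the pullbacks of $K$ to $P$, $W$ and $Y$. By Section~\ref{E:mu}(b), we are reduced to showing that $\sigma^!\mu_{K_W,L}$ is an isomorphism.

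\smallskip

{\bf Step 3.} Let $\zeta:Z\times\BA^1\to W$ be the locus $\xi=0$, and consider the localization triangle
\[
K^\circ\to K_W\to\zeta_*\zeta^*K_W.
\]
The object $\zeta^*K_W$ is pulled back from $Z$. So $\mu_{\zeta_*\zeta^*K_W,L}$ is an isomorphism by Section~\ref{E:mu}(b),(c). It remains to show that $\sigma^!$ kills both the source and the target of $\mu_{K^\circ,L}$.

For the target, note that $\pr_0\circ\,\sigma$ factors through $\zeta$ and that $\zeta^*K^\circ=0$. Hence
\[
\sigma^!\cHom(\pr_0^*K^\circ,\pr_1^!L)\simeq\cHom(\sigma^*\pr_0^*K^\circ,\sigma^!\pr_1^!L)=0.
\]

{\bf Step 4.} The source is $E\boxtimes_{\BA^1}L$, where $E:=\DD_{\BA^1}K^\circ$. The object $E$ is constructible, and satisfies $\zeta^!E\simeq\DD_{\BA^1}(\zeta^*K^\circ)=0$. Its restriction to $W_\eta=P\times\Gm$ is the pullback of $\DD(\nu_!\nu^*K_P)$. Thus we have a localization triangle
\[
J_!\bigl(\DD(\nu_!\nu^*K_P)\boxtimes L_\eta\bigr)\to E\boxtimes_{\BA^1}L\to I_*(E_s\boxtimes L_s),
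\]
where $I$ is the embedding of the special fiber $W_s\times Y_s$. By Section~\ref{E:dual}, the functor $\sigma^!$ kills the first term. Since $\sigma=I\circ(\zeta_s\times\Id)$, Section~\ref{E:six}(c) gives
\begin{equation} \label{Eq:source}
\sigma^!(E\boxtimes_{\BA^1}L)\simeq\zeta_s^!E_s\boxtimes L_s.
\end{equation}

The proof of \eqref{Eq:source} works for every affine $Y$ over $\BA^1$ and every constructible $L$. Take $Y=\BA^1$ and $L=\one$. The left hand side is then a $!$-restriction of $\zeta^!E=0$, and we conclude that $\zeta_s^!E_s=0$. Therefore \eqref{Eq:source} vanishes for all $Y$ and $L$.
\end{proof}
\end{Emp}

\section{Proof of Proposition~\ref{P:van}} \label{S:van}

For a scheme $X$, we write $\Gamma(X,-)$ for the $*$-pushforward to $\pt$. Let $j:\Gm\to\BA^1$ be the inclusion. Part (b) below is the contraction principle, and the argument is the standard one, which goes back to Springer \cite{Sp}.

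\begin{Lem} \label{L:contr}
Let $X$ be a separated scheme of finite type over $k$, and let $M\in\Shv(X)$.

\smallskip

\noindent{\em (a)} We have $\Gamma(\BA^1\times X,j_!\one\boxtimes M)=0$.

\smallskip

\noindent{\em (b)} Let $\rho:\BA^1\times X\to X$ be an action of the multiplicative monoid $\BA^1$ such that $\rho(0,-)$ is the constant map to a point $o\in X(k)$. If $\rho^*M\simeq\one\boxtimes M$ on $\Gm\times X$, then $\Gamma(X,M)\simeq o^*M$.
\end{Lem}

\begin{proof}
(a) By homotopy invariance, the restriction $\Gamma(\BA^1\times X,\one\boxtimes M)\to\Gamma(\{0\}\times X,M)$ is an isomorphism. The object in question is its fiber.

\smallskip

(b) Let $M'$ be the extension by zero of $M|_{X\smallsetminus o}$. We have to show that $\Gamma(X,M')=0$. The object $\rho^*M'$ vanishes on $\{0\}\times X$, and is isomorphic to $\one\boxtimes M'$ on $\Gm\times X$. Hence $\rho^*M'\simeq j_!\one\boxtimes M'$. Since $\rho(1,-)=\Id$, the identity of $\Gamma(X,M')$ factors through $\Gamma(\BA^1\times X,\rho^*M')$, which is zero by part~(a).
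\end{proof}

\begin{Emp}
\begin{proof}[Proof of Proposition~\ref{P:van} for motives]
\hfill

\smallskip

{\bf Step 1.} Call a pair $(P,\phi)$ {\em monomial} if $P$ is smooth, the ideal generated by $\phi_1,\ldots,\phi_m$ is invertible, and $Z_{\on{red}}$ is a strict normal crossings divisor, possibly empty. We claim that it suffices to prove the vanishing when $(P,\phi)$ and $(Y,t)$ are monomial, not necessarily affine, and $G=\one$, $F=\one$.

Put $U:=P\smallsetminus Z$. Constructible rational motives on $U$ form the thick subcategory generated by Tate twists of the objects $h_*\one$, where $h:U'\to U$ is projective and $U'$ is smooth and connected (see \cite[Sections~4.4 and 15.2]{CD}). Given such a $U'$, extend it to an integral scheme projective over $P$, blow up the ideal $(\phi_1,\ldots,\phi_m)$, and apply de Jong's theorem \cite[Theorem~4.1]{dJ}. We get a proper morphism $h':P'\to P$ such that $(P',\phi\circ h')$ is monomial and $U'':=h'^{-1}(U)$ is an alteration of $U'$.

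Since $U'$ and $U''$ are smooth, the fundamental class of $U''\to U'$, divided by the degree, exhibits $\one_{U'}$ as a direct summand of the pushforward of $\one_{U''}$. Hence $\nu_!G$ lies in the thick subcategory generated by twists of the objects $h'_*\nu'_!\one$, where $\nu':U''\to P'$ is the inclusion. In the same way, $F$ lies in the thick subcategory generated by twists of the pushforwards of $\one_{Y'_\eta}$, where $Y'\to Y$ is proper and $(Y',t)$ is monomial.

The scheme $V$ and the morphisms $J$ and $\sigma$ attached to $(P',Y')$ are obtained from those for $(P,Y)$ by base change along the proper morphism $P'\times Y'\to P\times Y$. So our claim follows from proper base change.

\smallskip

{\bf Step 2.} A constructible motive vanishes if its pullbacks to all points do. Fix a point of $Z\times Y_s$, and shrink $P$ and $Y$ around its projections. After renumbering, we may assume that
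\[
\phi_i=\gamma_i\phi_1,\qquad\phi_1=\epsilon\,x_1^{\alpha_1}\cdots x_r^{\alpha_r},\qquad t=\epsilon'\,y_1^{\beta_1}\cdots y_l^{\beta_l}.
\]
Here the $\gamma_i$ are functions, $\epsilon$ and $\epsilon'$ are units, the integers $r,l,\alpha_i,\beta_i$ are positive, and $x:P\to\BA^r$ and $y:Y\to\BA^l$ are smooth morphisms vanishing at our point.

By Section~\ref{E:dual}(a), we may replace $V$ by its closed subscheme given by $\xi_i=\gamma_i\xi_1$ for all $i$. In the coordinate $\theta:=\epsilon^{-1}\epsilon'\xi_1$, this subscheme is the base change of
\[
V_0:=\{(x,y,\theta)\in\BA^r\times\BA^l\times\BA^1\mid x^\alpha=y^\beta\theta\}
\]
along the smooth morphism $P\times Y\to\BA^r\times\BA^l$, and our point maps to the origin $o\in V_0$. Let $J_0:\BA^r\times\Gm^l\to V_0$ be the open locus $y^\beta\neq0$, and put
\[
M:=J_{0*}\bigl((j_!\one)^{\boxtimes r}\boxtimes\one\bigr).
\]
By smooth base change, it remains to show that $o^*M=0$.

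\smallskip

{\bf Step 3.} Choose an integer $e>0$ such that $e':=e\sum\alpha_i-\sum\beta_i>0$. The formula
\[
\lambda\cdot(x,y,\theta):=(\lambda^ex,\lambda y,\lambda^{e'}\theta)
\]
defines an action of the monoid $\BA^1$ which contracts $V_0$ to $o$. The group $\Gm$ preserves the open subsets used to define $M$. So, by smooth base change, $M$ satisfies the hypothesis of Lemma~\ref{L:contr}(b). Therefore
\[
o^*M\simeq\Gamma(V_0,M)\simeq\Gamma\bigl(\BA^r\times\Gm^l,(j_!\one)^{\boxtimes r}\boxtimes\one\bigr).
\]
As $r\geq1$, this is zero by Lemma~\ref{L:contr}(a).
\end{proof}
\end{Emp}

\begin{Emp}
\begin{proof}[Proof of Proposition~\ref{P:van} for $\ell$-adic sheaves]
Write $V=V_1\times_{\BA^1}Y$, where $V_1\subseteq P\times\BA^m\times\BA^1$ is given by $\phi(x)=t\xi$, and let $\Psi$ denote nearby cycles at $t=0$. The stalks of $J_*(\nu_!G\boxtimes F)$ on $V_s$ are the derived inertia invariants of the stalks of $\Psi_V(\nu_!G\boxtimes F)$. By Gabber's K\"unneth formula \cite[Th\'eor\`eme~4.7]{Il2},
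\[
\Psi_V(\nu_!G\boxtimes F)\simeq\Psi_{V_1}(\nu_!G\boxtimes\one)\boxtimes\Psi_Y(F).
\]
The closure of $P\times\Gm$ in $V_1$ is the classical deformation to the normal cone of $Z$. So the first factor is the Verdier specialization of $\nu_!G$. By Verdier's theorem (see \cite{Ve} or \cite[Proposition~1.4.2]{Va}), its restriction to the zero section is $(\nu_!G)|_Z=0$.
\end{proof}
\end{Emp}

\appendix

\section{Proof of Lemma~\ref{L:def}} \label{S:app}

Statements of this kind belong to the theory of \cite{HKR}. We give direct arguments for the form that we need.

\begin{Emp}
\begin{proof}[Proof of part (a)]
Let $\mathbb{T}$ be the tangent complex of $X\to X'$. It is perfect, of cohomological Tor-amplitude $\leq1$ (resp. $\leq0$). Consider an $R$-point of $\Df(X/Y)$, with underlying point $x\in X(R\mm t)$. For a connective $R$-module $M$, the space of its extensions to $R\oplus M$, relative to $\Df(X'/Y)$, is
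\[
\on{Maps}_{R\mm t}\bigl(x^*\LL_{X/X'},(R\mm t)\otimes_RM\bigr)\simeq\Omega^\infty(x^*\mathbb{T}\otimes_RM).
\]
Hence the tangent complex of $\Df(X/Y)\to\Df(X'/Y)$ at this point is $x^*\mathbb{T}$, viewed as an $R$-module. As an $R$-module, $R\mm t$ is the cone of $t:R\to R$. So this tangent complex is perfect, of rank zero, and of Tor-amplitude $\leq1$ (resp. $\leq0$).
\end{proof}
\end{Emp}

\begin{Emp}
\begin{proof}[Proof of part (b)]
Choose smooth morphisms $Y'\to Y$ and $Z\to X\times_YY'$ with $Y'$ and $Z$ affine; such $Z$ cover $X$. Choose a closed embedding $Z\to P:=Y'\times\BA^N$ over $Y'$.

\smallskip

(i) The morphism in question factors as
\[
\Df(Z/P)\to\Df(Z/Y')\to\Df(X\times_YY'/Y')\to\Df(X/Y).
\]
The last arrow is a base change of $Y'\to Y$, and the middle one is smooth by part~(a). The first arrow is a base change of $\BA^N\times\BA^1\to\Df(\BA^N/\pt)$. On $R$-points this is the map $R^N\to(R\mm t)^N$, so it is a $\mathbb{G}_a^N$-torsor.

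\smallskip

(ii) Let $\mathfrak{a}$ be the fiber of $\mathcal{O}(P)\to\mathcal{O}(Z)$. Choose finitely many generators of the module $\pi_0(\mathfrak{a})$. They define a morphism $\phi:P\to\BA^m$ and a factorization
\[
Z\to Z':=P\times_{\BA^m}\{0\}\to P
\]
such that $\mathcal{O}(Z')\to\mathcal{O}(Z)$ is bijective on $\pi_0$ and surjective on $\pi_1$.

The fiber of $R^m\to(R\mm t)^m$ is $R^m$, mapping by $\xi\mapsto t\xi$. Hence, by Section~\ref{E:def}(b), $\Df(Z'/P)$ is the derived zero locus of $\phi(x)-t\xi$ in $P\times\BA^m\times\BA^1$, and $Z'\times\BA^1$ is the locus $\xi=0$ in it. It remains to show that $\Df(Z/P)\to\Df(Z'/P)$ is a closed embedding on classical truncations.

If $R$ is classical, then $R\mm t$ is $1$-truncated, and $\pi_1(R\mm t)=\ker(t:R\to R)$ is a subset of $R$, functorially in $R$. The $1$-truncation of $\mathcal{O}(Z)$ is obtained from $\mathcal{O}(Z')$ by killing the kernel of $\pi_1\mathcal{O}(Z')\to\pi_1\mathcal{O}(Z)$ and truncating. Therefore $Z(R\mm t)\to Z'(R\mm t)$ is the inclusion of those components on which this kernel maps to zero in $\pi_1(R\mm t)$. Every element of the kernel thus defines a function on the classical truncation of $\Df(Z'/P)$, and the classical truncation of $\Df(Z/P)$ is the common zero locus of these functions.
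\end{proof}
\end{Emp}

\end{document}
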